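\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
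\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\phz}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\uG}{\underline{G}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Orig}{\mathcal{O}^{\mathrm{rig}}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\tld}[1]{\widetilde{#1}}
\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\nv}{\mathrm{nv}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\quo}{quo}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title[Local models without genericity]{Local models for tame potentially semistable deformation rings without genericity}
\author{Claude}
\date{Autonomous unpublished manuscript}

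\begin{document}

\begin{abstract}
We construct algebraic local models for the stacks of potentially crystalline and of potentially semistable Galois representations of arbitrary tame inertial type. The dimension $n$, the $p$-adic field and the Hodge type are arbitrary. The only hypothesis is $p>n(eh+2)$, where $e$ is the ramification index and the Hodge--Tate weights lie in $[0,h]$. Beyond an explicit polynomial bound on $p$, the model is global and is given by Fontaine's functor $D_{\mathrm{pst}}$. We deduce that the corresponding deformation rings, for all $p$ and all tame types, form a bounded family over $\Z$. We also describe all irreducible components of the reduced Emerton--Gee stack for large $p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $K$ be a finite extension of $\Q_p$, with ramification index $e$ and residue degree $f$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. Fix integers $n,h\geq 1$, an $n$-dimensional Hodge type $\lambda$ with weights in $[0,h]$, and a tame inertial type $\tau$. For $\rhobar:G_K\to\GL_n(\F)$, Kisin \cite{Kis08} constructed a framed deformation ring $R^{\lambda,\tau}_{\rhobar}$ of potentially semistable lifts of type $(\lambda,\tau)$. These rings are the versal rings of a $p$-adic formal algebraic stack $\cX^{\lambda,\tau}$ \cite{EG}. There is also a potentially crystalline version. All our results hold for both, and we use the same notation for the two.

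The rings $R^{\lambda,\tau}_{\rhobar}$ are defined through their generic fibers, and the definition gives no equations. Outside of Fontaine--Laffaille theory \cite{FL} and of computations in low dimension such as \cite{BM}, equations come from local models. Le--Le Hung--Levin--Morra \cite{MLM} identify the potentially crystalline rings with completions of projective schemes when $K$ is unramified, $\lambda$ is regular and $\tau$ is generic. Genericity there means that the inertial weights of $\tau$ avoid the zeros modulo $p$ of an inexplicit polynomial. Le Hung--M\'ezard--Morra \cite{LMM} treat non-generic types when $n=2$, $K$ is unramified, the weights are $0,1$ and $p>16f+7$. For the trivial type and small weights, Bartlett \cite{Bar} and Pham--Yin \cite{PY} model the special fiber of a resolution of the crystalline stack. For all tame types, Wang \cite{Wang} describes the potentially semistable stack by Breuil--Kisin modules subject to an integrality condition in $\Ainf$, which is not a finite system of algebraic equations.

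In this paper we prove a local model theorem for all tame types, in every dimension and for every Hodge type. Write each character of $\tau^\vee$ as a product of fundamental characters with exponents in $[0,p-1]$, not all equal to $p-1$, and let $r=r(\tau)$ be the largest exponent that occurs. Let $\cJ=\Z/f\Z$ and $\uG=\GL_n^{\cJ}$, and let $E_j=v^e+pc_j$ ($j\in\cJ$) be the conjugates of an Eisenstein polynomial for $K$. The model $\tld M^{\lambda,\tau}$ is an $\cO$-scheme of finite type with a $\uG$-action. It parametrizes tuples $(\Lambda_j,\kappa_j,Z_j)_{j\in\cJ}$, where
\begin{itemize}
\item $\Lambda_j$ is a lattice between $R[v]^n$ and $v^{-r}E_j^{-h}R[v]^n$, and $\kappa_j$ is a basis of $\Lambda_j/v\Lambda_j$;
\item $Z_j$ is an $n\times n$ matrix whose eigenvalues are prescribed by $\tau$;
\item the operator $E_j\cdot(v\frac{d}{dv}+Z_j)$ preserves $\Lambda_j$, acts on $\Lambda_j/v\Lambda_j$ by $c_jZ_{j+1}$, and has eigenvalues prescribed by $\lambda$ at the roots of $E_j$.
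\end{itemize}
More precisely, $\tld M^{\lambda,\tau}$ is the reduced flat part of the scheme with these equations (Definition \ref{def:model}).

\begin{thm}[Theorem \ref{thm:main}, Lemma \ref{lem:twist}]\label{thm:intro:main}
Assume $r(\tau)+eh\leq p-2$. Then $\cX^{\lambda,\tau}_{\F}\cong[\tld M^{\lambda,\tau}_{\F}/\uG]$, and a $\uG$-torsor over $\cX^{\lambda,\tau}$ is Zariski locally isomorphic to the $p$-adic completion of $\tld M^{\lambda,\tau}$. In particular each non-zero $R^{\lambda,\tau}_{\rhobar}$ is a completed local ring of $\tld M^{\lambda,\tau}$, up to power series variables.

If $p>n(eh+2)$, then every tame type satisfies the hypothesis after twisting by a character of $G_K$.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item The Hodge type need not be regular, and $\tau$ may have repeated characters. For trivial $\tau$ one obtains models for all semistable deformation rings in the range $eh\leq p-2$.
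\item The bound does not involve $f$ or the singularities of the model. In the setting of \cite{LMM} it reads $p\geq7$. For generic types it replaces the polynomial condition in the local model theorem of \cite{MLM} by an explicit inequality.
\item The constant $p-2$ cannot be increased to $p-1$, see \S\ref{subsec:examples}.
\item We do not study normality or irreducibility of the local rings of $\tld M^{\lambda,\tau}$, and we say nothing about wild types.
\end{enumerate}
\end{rmk}

Filtered $(\phz,N)$-modules with descent data of type $(\lambda,\tau)$ give points of the generic fiber of $[\tld M^{\lambda,\tau}/\uG]$. For larger $p$, this construction extends to an isomorphism of the integral moduli stacks.

\begin{thm}[Theorem \ref{thm:period}]\label{thm:intro:period}
Put $\delta=en^2(nf+1)$ and assume $r(\tau)+eh+\delta\leq p-2$, which holds after a twist if $p>n(eh+\delta+2)$. Then there is an isomorphism
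\[
\cX^{\lambda,\tau}\;\cong\;[\tld M^{\lambda,\tau}/\uG]^{\wedge_p}
\]
which is given by $D_{\mathrm{pst}}$ on points of characteristic zero.
\end{thm}

This is a Fontaine--Laffaille theory for tamely potentially semistable representations. The Galois stable lattices in such a representation are the integral points of $[\tld M^{\lambda,\tau}/\uG]$ which extend its filtered module.

Caruso--David--M\'ezard \cite{CDM} proposed that these deformation rings should be independent of $p$ in a suitable sense, and \cite{LMM} confirms this in the cases treated there. The size of $\tld M^{\lambda,\tau}$ appears to grow with $r(\tau)$, hence with $p$. We show that it does not.

\begin{thm}[Theorem \ref{thm:bounded}, Corollaries \ref{cor:HS}, \ref{cor:st}]\label{thm:intro:indep}
Fix $n,e,f,h$.
\begin{enumerate}
\item There is a flat morphism $\mathbb M\to\mathbb B$ of schemes of finite type over $\Z$ such that, for all $p>n(eh+2)$ and all $K,\lambda,\tau$, the stack $\cX^{\lambda,\tau}$ is smooth locally isomorphic to the $p$-adic completion of the fiber of $\mathbb M$ over an $\cO$-point of $\mathbb B$.
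\item As $p$ runs over all primes and $K,\lambda,\tau,\rhobar$ vary, the rings $R^{\lambda,\tau}_{\rhobar}/\varpi$ have only finitely many Hilbert--Samuel functions.
\item If $e=1$ and $\lambda$ is fixed, the semistable stacks of Hodge type $\lambda$ for all large $p$ arise from a single stack over $\Z[\mathbf p]$, by setting $\mathbf p=p$ and completing.
\end{enumerate}
\end{thm}

Finally, the irreducible components of the reduced Emerton--Gee stack $\cX_{n,\mathrm{red}}$ are indexed by Serre weights, and \cite{MLM} describes those with generic weight. Since we allow every tame type, we obtain all of them. Let $\eta$ be the Hodge type with weights $0,1,\dots,n-1$ at each embedding.

\begin{cor}[Corollary \ref{cor:components}]
If $n\geq2$ and $p>n(e(n-1)+2)$, then every irreducible component of $\cX_{n,\mathrm{red}}$ is isomorphic to $[C/\uG]$, for an irreducible component $C$ of some $\tld M^{\eta,\tau}_{\F}$.
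\end{cor}

\subsection{Methods}
For non-generic $\tau$, a mod $p$ representation can have a positive dimensional family of Breuil--Kisin modules $\fM$ with descent data. Following an idea of \cite{LMM}, we retain only the module $\fN$ of invariants under the descent data. The cokernel of its Frobenius is killed by $v^rE^h$, so that $\fN$ is unique when $r+eh\leq p-2$. The descent data is then recovered in characteristic zero from the residue of Kisin's connection \cite{Kis06} on $\fN$. We keep the residue $Z$ of the Frobenius pullback of this connection as a coordinate. Its semisimple part records $\tau$, its nilpotent part records the monodromy operator, and modulo $p$ it records the part of the Galois action that $\fN$ does not see.

The existence of the connection is a transcendental condition on $(\fN,Z)$. In \cite{MLM,LMM}, the true moduli space is compared with an algebraic one modulo a large power of $p$, and the congruence is lifted by Elkik's theorem. The resulting bounds depend on the singularities of the model. We instead construct an automorphism of the ambient formal scheme which carries the true condition exactly onto the algebraic one (Proposition \ref{prop:straighten}). It is a gauge transformation, and it only has to trivialize the connection to finite order along $vE=0$. This avoids the small denominators produced by nearly resonant eigenvalues of $Z$. If one trivializes the connection completely and pays for those denominators, one obtains Theorem \ref{thm:intro:period}.

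It remains to attach an integral $G_K$-action to $(\fN,Z)$ in families, and to recover $Z$ from it modulo $p$. We use the Taylor series of the connection, as in \cite{Liu08,Liu10}, and remove its denominators by means of Frobenius. All estimates take place on the closed disc through the roots of $E$, which is also the setting of \cite{Bar,PY}. The lattice $\Lambda$ is a Hodge--Pink structure along $E=0$ in the sense of \cite{GL}, and Theorem \ref{thm:intro:period} is an integral form of the period morphism of \cite{PR}.

\subsection{Notation}\label{subsec:notation}
Let $k$ be the residue field of $K$, and $W=W(k)$ with its Frobenius $\phz$. Index the embeddings $W\to\cO$ by $\cJ$, with $\sigma_j=\sigma_0\circ\phz^{-j}$. For an $\cO$-algebra $R$ put $W_R=W\otimes_{\Z_p}R=R^{\cJ}$, so that $\phz(y)_j=y_{j-1}$ and $\uG(R)=\GL_n(W_R)$. Put $\fS_R=W_R[\![v]\!]$, with $\phz(v)=v^p$ and $\partial=v\frac{d}{dv}$. Thus $\partial\phz=p\phz\partial$.

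Our hypotheses always imply $e<p-1$. We may therefore choose a uniformizer $\pi$ of $K$ with minimal polynomial $E=v^e+pc$, where $c\in W^\times$. Choose compatible roots of $\pi$ of all orders and put $K_\infty=K(\pi^{1/p^\infty})$. Let $\cO_C^\flat$ be the tilt of the ring of integers of $C=\widehat{\ovl K}$, with maximal ideal $\fm^\flat$. Embed $W[\![v]\!]$ in $\Ainf=W(\cO_C^\flat)$ by $v\mapsto[\pi^\flat]$, and let $\bA_R$ be the $(p,v)$-adic completion of $\Ainf\otimes_{\Z_p}R$. Fix a compatible system $\epsilon$ of primitive $p$-power roots of unity. For $g\in G_K$ define $\ell(g)\in\Z_p$ by $g(v)=[\epsilon]^{\ell(g)}v$, and put $t_g=\ell(g)\log[\epsilon]$.

All functors are covariant. A Hodge type $\lambda$ gives, for each embedding $\iota:K\to\cO[1/p]$, the jumps $\lambda_{\iota,1},\dots,\lambda_{\iota,n}$ of the filtration on $D_{\mathrm{dR}}$. The cyclotomic character $\varepsilon$ has weight $-1$. The inertial type is the representation of $I_K$ on $D_{\mathrm{pst}}$.

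Let $\cX_n$ be the Emerton--Gee stack. If $R$ is of finite type over some $\cO/\varpi^a$, then $\cX_n(R)$ is the groupoid of rank $n$ projective \'etale $\phz$-modules over $\bA_R[1/v]$ with a continuous semilinear $G_K$-action commuting with $\phz$. The same objects with $G_{K_\infty}$ in place of $G_K$ are equivalent, by base change, to \'etale $\phz$-modules over $\fS_R[1/v]$ \cite[Proposition 2.7.8]{EG}.

An \emph{integral point} is a point with values in the ring of integers $\cO'$ of a finite extension of $\cO[1/p]$. The stack $\cX^{\lambda,\tau}$ is a closed substack of $\cX_n$, which is $p$-adic, flat and of finite type over $\Spf\cO$. Its integral points are the lattices in potentially semistable (resp.\ potentially crystalline) representations of type $(\lambda,\tau)$ \cite[\S4.8]{EG}. Its versal rings $R_{\rhobar}^{\lambda,\tau}$ are reduced \cite{Kis08}, \cite[\S3.3]{BG}.

The \emph{reduced flat part} of an $\cO$-scheme of finite type is the reduced closure of its generic fiber. Its $p$-adic completion is flat and reduced, by excellence. On a flat reduced $p$-adic formal scheme of finite type, a function (or an element of a completed local ring) which vanishes at all integral points is zero. Thus flat reduced closed formal subschemes, and morphisms from them to separated targets, are determined by integral points.

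\section{Tame types, connections and Breuil--Kisin modules}

\subsection{Exponents of a tame type}
Let $\tau$ be a tame inertial type. Choose $m$ prime to $p$ such that $\tau$ is trivial on the inertia group of $L=K(\zeta_m,\pi^{1/m})$. Let $k'$ be the residue field of $L$, and assume that $\cO[1/p]$ contains the conjugates of $L$. Put $\Delta=\Gal(L/K)=\Gal(LK_\infty/K_\infty)$.

For $\sigma:W(k')\to\cO$ and $g\in I_K$, put $\omega_\sigma(g)=\sigma(g(\pi^{1/m})/\pi^{1/m})$. If $\sigma$ extends $\sigma_j$, we can write
\[
\tau\cong\bigoplus_{i=1}^n\omega_\sigma^{-ma_{j,i}},\qquad 1>a_{j,1}\geq\dots\geq a_{j,n}\geq0,\qquad a_{j,i}\in\tfrac1m\Z .
\]
The $a_{j,i}$ are the \emph{exponents} of $\tau$. They do not depend on $m$, nor on the choice of $\sigma$, since $\tau$ extends to the Weil group. The fractional parts of the numbers $pa_{j-1,i}$ are the $a_{j,i}$, in some order. Their integer parts are the exponents of fundamental characters used in the introduction, so
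\[
r(\tau)=\max_{j,i}\lfloor pa_{j,i}\rfloor .
\]

\begin{lemma}\label{lem:twist}
Let $b\geq1$ be an integer with $p>n(b+2)$. There is a tame character $\chi$ of $G_K$ of finite order such that $r(\tau\otimes\chi)+b\leq p-2$.
\end{lemma}
\begin{proof}
For each $j$, the classes of $a_{j,1},\dots,a_{j,n}$ in $\mathbb R/\Z$ lie in an arc $[\alpha_j,\alpha_j+1-\frac1n]$. Let $\theta_j\in[0,1)$ be the fractional part of $p\alpha_{j-1}-\alpha_j$, and put $\beta_j=\sum_{i\geq1}\theta_{j+i}p^{-i}\in[0,\frac1{p-1})$. Then $p\beta_{j-1}-\beta_j=\theta_j$, so $p(\beta_{j-1}-\alpha_{j-1})\equiv\beta_j-\alpha_j$ modulo $\Z$. Hence the $\beta_j-\alpha_j$ are, modulo $\Z$, the exponents of a character of $I_K$ of order dividing $p^f-1$. It extends to a character $\chi$ of $G_K$ of finite order. Every exponent $a$ of $\tau\otimes\chi$ satisfies
\[
pa<p-\frac pn+\frac p{p-1}\leq p-1-b.\qedhere
\]
\end{proof}

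Twisting by $\chi$ identifies $\cX^{\lambda,\tau}$ with $\cX^{\lambda,\tau\otimes\chi}$. Until \S\ref{subsec:indep} we put
\[
r=r(\tau),\qquad Q=v^rE^h,\qquad d=\deg Q=r+eh,
\]
and we \emph{assume that $d\leq p-2$}.

\subsection{Lattices stable under a connection}
Let $F$ be a field of characteristic zero. Let $\mathcal D$ be a finite dimensional $F(\!(y)\!)$-vector space with an operator $\nabla$ satisfying the Leibniz rule for $y\frac d{dy}$. The \emph{residue} of a $\nabla$-stable lattice $\Lambda\subset\mathcal D$ is the induced endomorphism of $\Lambda/y\Lambda$.

\begin{lemma}\label{lem:lattices}
\begin{enumerate}
\item Let $\Lambda_1,\Lambda_2$ be stable lattices. Suppose $\alpha_2-\alpha_1\notin\Z_{>0}$ whenever $\alpha_i$ is an eigenvalue of the residue of $\Lambda_i$. Then $\Lambda_1\subset\Lambda_2$. In particular, at most one stable lattice has a residue with all eigenvalues in $\Q\cap[0,1)$.
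\item If some stable lattice has a residue with integer eigenvalues, then some stable lattice has nilpotent residue.
\item If $\mathcal D=V(\!(y)\!)$ and $\nabla V=0$, then the stable lattices are the $\sum_iy^{-i}\mathrm{Fil}^iV[\![y]\!]$, for $\mathrm{Fil}^\bullet$ a finite decreasing filtration of $V$. The residue has the eigenvalue $-i$ with multiplicity $\dim\mathrm{gr}^iV$.
\end{enumerate}
\end{lemma}
\begin{proof}
These facts are classical. For (1), take $s$ minimal with $y^s\Lambda_1\subset\Lambda_2$. The map $y^s\Lambda_1/y^{s+1}\Lambda_1\to\Lambda_2/y\Lambda_2$ is non-zero and commutes with $\nabla$. So $s=\alpha_2-\alpha_1$ for some eigenvalues, and $s\leq0$. For (2), replacing $\Lambda$ by the preimage of a sum of generalized eigenspaces in $\Lambda/y\Lambda$ raises the other eigenvalues by one, and replacing it by $y^{-1}\Lambda$ lowers all of them by one. For (3), a stable lattice is the product of its intersections with the eigenspaces $y^iV$.
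\end{proof}

\subsection{Breuil--Kisin modules}
Let $u=[(\pi^{1/m})^\flat]$, so that $u^m=v$, and let $\fS_L=W(k')[\![u]\!]\subset\Ainf$. The group $G_{K_\infty}$ acts on $\fS_L$ through $\Delta$. Let $\Orig\supset\fS_L$ be the ring of functions on the open unit disc in $u$, and let $\Pi=\prod_{i\geq0}\phz^i(E/E(0))\in\Orig$.

A \emph{Breuil--Kisin module} is a finite free $\fS_L$-module $\fM$ with an injection $\phz^*\fM\to\fM$ whose cokernel is killed by $E^h$. A \emph{connection} on it is an operator $\nabla:\fM\otimes\Orig\to\Pi^{-1}(\fM\otimes\Orig)$ which satisfies the Leibniz rule for $\partial$ and the relation $\nabla\phz=p\phz\nabla$. We write $\nabla'$ for its pullback to $\phz^*\fM$, so that $\nabla'(1\otimes y)=p\otimes\nabla y$.

The following collects what we need from integral $p$-adic Hodge theory. Items (1) and (2) are in \cite[\S\S1.2, 1.3, 2.1]{Kis06}, item (3) is in \cite[\S5]{Liu08} and \cite{Liu10}, and item (4) is in \cite[\S3.5]{Liu08}. We have dualized the functors of these papers and rescaled $N$ by a $p$-adic unit.

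\begin{thm}[Kisin, Liu]\label{thm:KL}
To a $G_L$-stable lattice $\rho$ in a semistable representation of $G_L$ with weights in $[0,h]$ is attached, functorially, a Breuil--Kisin module with connection $(\fM,\nabla)$. It comes with an isomorphism $\fM\otimes W(C^\flat)\cong\rho\otimes W(C^\flat)$ compatible with $\phz$ and $G_{LK_\infty}$, and the following hold.
\begin{enumerate}
\item $\fM$ is the only Breuil--Kisin module spanning the \'etale $\phz$-module of $\rho$. Every Breuil--Kisin module with connection is isogenous to one of this form.
\item $(\fM/u\fM)[1/p]$ is identified with $D=D_{\mathrm{st}}(\rho[1/p])$, and $\nabla$ induces $N$ on it. This lifts uniquely to a $\phz$-equivariant map $\xi:D\otimes\Orig\to\fM\otimes\Orig$, which takes $\partial+N$ to $\nabla$. On the disc $|v|\leq|\pi|$, the map $\xi$ identifies $D\otimes\Orig$ with $\phz^*\fM\otimes\Orig$. The Hodge filtration corresponds to the filtration of $(\phz^*\fM/E\phz^*\fM)[1/p]$ induced by the $\phz^*\fM\cap E^i\fM$.
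\item $G_L$ preserves $\phz^*\fM\otimes\Ainf$. For $g\in G_L$ and $y\in\phz^*\fM$ we have $g(y)=\sum_{i\geq0}\frac{t_g^i}{i!}\nabla'^{\,i}(y)$ in $\phz^*\fM\otimes B_{\mathrm{cris}}^+$.
\item If $h\leq p-2$, then $\nabla'$ preserves $\phz^*\fM\otimes S$, where $S$ is the $p$-completed divided power envelope of $\fS_L$ along $E$.
\end{enumerate}
\end{thm}

Let now $\rho:G_K\to\GL_n(\cO')$ be semistable over $L$, with weights in $[0,h]$. By transport of structure, $G_{K_\infty}$ acts on $\fM$ through $\Delta$, compatibly with $\phz$, with $\nabla$ and with its action on $D$. Put $\fN(\rho)=\fM^\Delta$.

\begin{prop}\label{prop:dictionary}
Let $(\lambda',\tau')$ be the type of $\rho$, and $\fN=\fN(\rho)$.
\begin{enumerate}
\item $\fN$ is free of rank $n$ over $\fS_{\cO'}$, and $\fN\otimes\fS_L[1/u]=\fM[1/u]$.
\item Let $X=(X_j)$ be the residue of $\nabla$ on $(\fN/v\fN)[1/p]$. The eigenvalues of $X_j$ are the exponents of $\tau'$ at $j$, and $X$ is semisimple if and only if $\rho$ is potentially crystalline. Moreover $pX$ preserves $\fN/v\fN$.
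\item The cokernel of $\phz^*\fN\to\fN$ is killed by $v^{r(\tau')}E^h$. If $\iota$ extends $\sigma_j$, the $j$-th component of this map has elementary divisors $(v-\iota(\pi))^{\lambda'_{\iota,i}}$ at $v=\iota(\pi)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) As $L/K$ is tame, some $\alpha\in W(k')$ satisfies $\sum_{g\in\Delta}g(\alpha)=1$. The projector $y\mapsto\sum_gg(\alpha y)$ shows that taking $\Delta$-invariants is exact and that $\fN$ is a direct summand of $\fM$. So $\fN$ is maximal Cohen--Macaulay over the regular ring $\fS_{\cO'}$, hence projective. The rest is Galois descent along $W[\![v]\!][1/v]\to\fS_L[1/u]$.

(2) The space $(\fN/v\fN)[1/p]=(\fM/u^m\fM)^\Delta[1/p]$ is filtered with graded pieces $(u^iD)^\Delta$, $0\leq i<m$, on which $\nabla$ acts by $i/m+N$. The $j$-th component of $(u^iD)^\Delta$ is the $\omega_\sigma^{-i}$-eigenspace of $I_K$ in $D_\sigma$, for any $\sigma$ extending $\sigma_j$. This gives the eigenvalues. Since the numbers $i/m$ are distinct, $X$ is semisimple exactly when $N=0$.

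Let $\cN$ be the matrix of $\nabla$ in a basis of $\fM$. By Theorem \ref{thm:KL}(4), $p\phz(\cN)$ has entries in $S$. In an element of $S$, the coefficients of $u^i$ are integral for $i<pme$. Hence those of $p\cN$ are integral for $i<me$, and $p\nabla$ preserves $\fM/u^m\fM$.

(3) The inclusion $v^{r(\tau')}E^h\fN\subset\phz^*\fN$ can be checked at primes of height one. At those not containing $v$ it follows from (1). At $v=0$, the eigenvalues of the residue are less than $r(\tau')+1$ on $\phz^*\fN$ and at least $r(\tau')$ on $v^{r(\tau')}\fN$, so Lemma \ref{lem:lattices}(1) applies. The elementary divisors are given by Theorem \ref{thm:KL}(2).
\end{proof}

\section{Models}

\subsection{The local model}\label{subsec:model}
Let $\Gr^Q$ be the projective $\cO$-scheme whose $R$-points are the $W_R[v]$-modules
\[
W_R[v]^n\subset\Lambda\subset Q^{-1}W_R[v]^n
\]
such that $Q^{-1}W_R[v]^n/\Lambda$ is projective over $R$. Such a $\Lambda$ is projective of rank $n$ over $W_R[v]$. Let $\Gr^Q_1\to\Gr^Q$ be the torsor of isomorphisms $\kappa:\Lambda/v\Lambda\cong W_R^n$.

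Let $\fz^\tau$ be the scheme of $Z\in\Mat_n(W_R)$ such that $Z_{j}$ has characteristic polynomial $\prod_i(T-pa_{j-1,i})$ for all $j$. In the potentially crystalline case we also require that $Z_j$ be killed by the product of the distinct linear factors of this polynomial. Put $H=\Gr_1^Q\times\fz^\tau$. An element $g\in\uG$ acts on $H$ by
\[
(\Lambda,\kappa,Z)\mapsto\big(\phz(g)\Lambda,\ g\kappa\phz(g)^{-1},\ \phz(g)Z\phz(g)^{-1}\big).
\]

\begin{defn}\label{def:model}
Let $\tld M^{\nv}\subset H$ be the closed subscheme defined by the following conditions.
\begin{enumerate}
\item[(M1)] The operator $E\cdot(\partial+Z)$ preserves $\Lambda$.
\item[(M2)] Its matrix $P$ on $\Lambda/v\Lambda$, with respect to $\kappa$, satisfies $Z=\phz(c^{-1}P)$.
\item[(M3)] For each $\iota$ extending $\sigma_j$, its characteristic polynomial on $\Lambda_j/(v-\iota(\pi))\Lambda_j$ is $\prod_i(T-epc_j\lambda_{\iota,i})$.
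\end{enumerate}
The local model $\tld M=\tld M^{\lambda,\tau}$ is the reduced flat part of $\tld M^{\nv}$.
\end{defn}

Consider a $\Qpbar$-point satisfying (M1), and put $y=v-\iota(\pi)$. The connection $\partial+Z_j$ has no singularity at $y=0$. Also $E_j\partial$ is the product of $y\frac d{dy}$ with a function whose value at $y=0$ is $-epc_j$. By Lemma \ref{lem:lattices}(3), $\Lambda_j$ is given near $y=0$ by a filtration, and (M3) says that the standard lattice has elementary divisors $y^{\lambda_{\iota,i}}$ in $\Lambda_j$.

In particular, a filtered $(\phz,N,\Delta)$-module $D$ of type $(\lambda,\tau)$ defines a $\Qpbar$-point $x(D)$ of $[\tld M/\uG]$, as follows (in the potentially crystalline case we assume $N=0$). The role of $W_R^n$ is played by
\[
V=\bigoplus_{0\leq i<m}(u^{pi}D)^\Delta ,
\]
with $Z$ acting as $pi/m+N$ on the $i$-th summand. Then $V[v^{\pm1}]=(D[u^{\pm1}])^\Delta$ and $V[v]/E=D_{\mathrm{dR}}$. The lattice $\Lambda$ is $(D[\![u]\!])^\Delta$ at $v=0$, and is given by the Hodge filtration along $E=0$. Finally $\kappa$ is the isomorphism $\phz^*(\Lambda/v\Lambda)\cong V$ induced by the Frobenius of $D$.

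We can now state the two comparison theorems.

\begin{thm}\label{thm:main}
Assume $d\leq p-2$. There are a $\uG$-torsor $\tld\cX\to\cX^{\lambda,\tau}$ and a $\uG$-equivariant isomorphism $\tld\cX_\F\cong\tld M_\F$ with the following property. For every affine open $\cU\subset H$, this isomorphism lifts to an isomorphism between $(\tld M\cap\cU)^{\wedge_p}$ and the corresponding open formal subscheme of $\tld\cX$. If $x\in\tld M(\F)$ lies over $\rhobar$, then
\[
R^{\lambda,\tau}_{\rhobar}[\![y_1,\dots,y_{fn^2}]\!]\cong\widehat{\cO}_{\tld M,x}[\![y'_1,\dots,y'_{n^2}]\!].
\]
\end{thm}

\begin{thm}\label{thm:period}
Assume $d+\delta\leq p-2$, where $\delta=en^2(nf+1)$. There is an isomorphism $\cX^{\lambda,\tau}\cong[\tld M/\uG]^{\wedge_p}$ which sends each integral point $\rho$ to a point with generic fiber $x(D_{\mathrm{pst}}(\rho))$.
\end{thm}

The proofs have two parts. In the rest of this section we define a moduli space of $\phz$-modules with connection and identify it locally with $\tld M$. In Section \ref{sec:galois} we identify it with a torsor over $\cX^{\lambda,\tau}$.

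\subsection{Loop groups and charts}
Let $R$ be a $p$-adically complete $\cO$-algebra. Let $LG^Q(R)$ be the set of $A\in\Mat_n(\fS_R)$ for which there is $A^\sharp\in\Mat_n(\fS_R)$ with $AA^\sharp=A^\sharp A=Q$. Let $L_1^+G(R)=1+v\Mat_n(\fS_R)$.

We have $W_R[v]/vQ=\fS_R/vQ$. So $A\in LG^Q(R)$ defines a point $[A]\in\Gr_1^Q(R)$, with lattice $A^{-1}\fS_R^n$ and $\kappa(A^{-1}y)=y(0)$. Since $\kappa$ can always be lifted to a basis, this gives the usual description
\[
\Gr_1^Q(R)=L_1^+G(R)\backslash LG^Q(R).
\]

By a \emph{pair} over $R$ we mean an element $(A,Z)\in LG^Q(R)\times\fz^\tau(R)$. We view $A$ as the matrix of the Frobenius $\phz^*\fN\to\fN$ of $\fN=\fS_R^n$, and $Z$ as an endomorphism of $\phz^*\fN/v\phz^*\fN$. A change of basis $g\in\GL_n(\fS_R)$ acts by
\begin{equation}\label{eq:basechange}
(A,Z)\mapsto\big(gA\phz(g)^{-1},\ \phz(g(0))Z\phz(g(0))^{-1}\big).
\end{equation}
Let $\tld Y$ be the quotient of the functor of pairs by this action of $L_1^+G$, as a Zariski sheaf on rings in which $p$ is nilpotent. It carries an action of $\uG$.

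The next lemma is a version of the gauge bases of \cite[\S5.2]{MLM} and of the straightening in \cite[\S3]{LMM}.

\begin{lemma}\label{lem:charts}
The action of $L_1^+G$ is free, and $(A,Z)\mapsto([A],Z)$ induces a $\uG$-equivariant isomorphism $\tld Y_\F\cong H_\F$. Let $\cU\subset H$ be an affine open, and choose a pair over $\cO(\cU)^{\wedge_p}$ lifting the tautological point. Then the resulting map $\cU^{\wedge_p}\to\tld Y$ is an open immersion. In particular $\tld Y$ is a $p$-adic formal scheme of finite type.
\end{lemma}
\begin{proof}
Let $(A,Z)$ be a pair over a ring in which $p$ is nilpotent. Let $g,g'\in L_1^+G$ be congruent modulo $(\varpi^{a+1},\varpi^av^b)$, with $a\geq0$ and $b\geq1$. Since $\varpi^aQ\equiv\varpi^av^d$ modulo $\varpi^{a+1}$, we have
\begin{equation}\label{eq:contraction}
A\phz(g')^{-1}\in\big(1+\varpi^av^{pb-d}\Mat_n(\fS_R)\big)A\phz(g)^{-1}\pmod{\varpi^{a+1}},
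\end{equation}
and $pb-d\geq b+1$. Taking $a=0$ and $b=1$, we see that the map $\tld Y_\F\to H_\F$ is well defined. It is clearly equivariant.

Suppose that $([A],Z)$ lies in $\cU$. Then so does $([A\phz(g)^{-1}],Z)$ for each $g\in L_1^+G$, since this can be checked modulo $\varpi$. Let $F(g)\in L_1^+G$ be the unique element such that $(F(g)A\phz(g)^{-1},Z)$ is the chosen lift of this point. By \eqref{eq:contraction}, $F(g)\equiv F(g')$ modulo $(\varpi^{a+1},\varpi^av^{b+1})$. Iterating $F$, we see that a fixed point of $F$ modulo $\varpi^a$ lifts uniquely to a fixed point modulo $\varpi^{a+1}$. So $F$ has a unique fixed point. In other words, there is a unique $g\in L_1^+G$ such that $(gA\phz(g)^{-1},Z)$ is the chosen lift of a point of $\cU$. All the assertions follow.
\end{proof}

\subsection{The monodromy condition}
In this subsection $R$ is a flat $p$-adically complete $\cO$-algebra, topologically of finite type. Fix $\vt\in\cO$ with $\vt^e\in p\cO^\times$. Put
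\[
\cT_R=W_R\langle x\rangle\supset\fS_R,\qquad v=\vt x,\qquad w=\phz(x)=\vt^{p-1}x^p .
\]
This is the ring of functions bounded by $1$ on the disc $|v|\leq|\pi|$. It is stable under $\partial$ and $\phz$, and contains $W_R[\![w]\!]$. We have $E=\vt^eE_0$, where $E_0-x^e$ is a unit of $W_\cO$. Thus $E$ and $\partial E$ lie in $p\cT_R$, and
\[
\gamma=p/\phz(E)\in W_\cO[\![w]\!]^\times,\qquad\gamma(0)=\phz(c)^{-1}.
\]
Let $\quo$ denote the quotient in Weierstrass division by $Q=\vt^dx^rE_0^h$ on $\cT_R[1/p]$. Division by $Q$ in $\fS_R$, and by $x^rE_0^h$ in $\cT_R$, gives
\begin{equation}\label{eq:quo}
\quo(\fS_R)\subset\fS_R,\qquad\quo(\cT_R)\subset\vt^{-d}\cT_R .
\end{equation}

\begin{defn}\label{def:horizontal}
A pair $(A,Z)$ over $R$ is \emph{horizontal} if there is $\cP\in\Mat_n(\cT_R[1/p])$ such that, with $\cZ=\gamma\phz(\cP)$,
\[
\cP A=E(A\cZ-\partial A),\qquad\cZ(0)=Z.
\]
A pair over $\cO'$ has \emph{type $\lambda$} if $A_j$ has elementary divisors $(v-\iota(\pi))^{\lambda_{\iota,i}}$ at $v=\iota(\pi)$, for all $j$ and all $\iota$ extending $\sigma_j$.
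\end{defn}

Put $\nabla=\partial+\cP/E$ and $\nabla'=\partial+\cZ$. Then $\nabla'$ is the Frobenius pullback of $\nabla$, and the first equation reads $\nabla\circ A=A\circ\nabla'$. So horizontality says that $\fN$ has a connection on the disc $|v|\leq|\pi|$ which has logarithmic poles along $vE=0$, is compatible with Frobenius, and whose pullback has residue $Z$. Both conditions of Definition \ref{def:horizontal} are invariant under \eqref{eq:basechange}.

It will be important that $\cP$ and $\cZ$ can be defined for pairs which are not horizontal.

\begin{lemma}\label{lem:connection}
For any pair $(A,Z)$ over $R$, the system
\[
\cP=\quo\big(E(A\cZ-\partial A)A^\sharp\big),\qquad \cZ=Z+\gamma\phz(\cP)-\gamma(0)\phz(\cP(0))
\]
has a unique solution in $\Mat_n(\cT_R[1/p])$. It commutes with base change, and satisfies $\cP\in\Mat_n(\cT_R)$ and $\cZ\in Z+w\Mat_n(W_R[\![w]\!])$. The pair is horizontal if and only if
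\[
\cP_A=E(A\cZ-\partial A)A^{-1}
\]
lies in $\Mat_n(\cT_R[1/p])$ and $Z=\phz(c^{-1}\cP_A(0))$. In that case $\cP=\cP_A$ is the unique matrix as in Definition \ref{def:horizontal}.
\end{lemma}
\begin{proof}
Substituting the second equation in the first, we look for a fixed point of an affine map of $\Mat_n(\cT_R[1/p])$. Its value at $0$ lies in $\Mat_n(\fS_R)$, by \eqref{eq:quo}. If $\cP\in\Mat_n(\cT_R)$, then $\cZ-Z$ has entries in $wW_R[\![w]\!]\subset\vt^{p-1}\cT_R$. So the linear part of the map sends $\Mat_n(\cT_R)$ into $\vt^{p-1-d}\Mat_n(\cT_R)$, and $p-1-d\geq1$. This proves the first assertions.

A matrix $\cP$ as in Definition \ref{def:horizontal} solves the system and equals $\cP_A$. Conversely, if $\cP_A$ has no poles then $\cP=\cP_A$, and the condition on $\cP_A(0)$ gives $\cZ=\gamma\phz(\cP)$.
\end{proof}

\subsection{Straightening the monodromy condition}
Keep the notation of Lemma \ref{lem:connection}, and put
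\[
\mathsf D(U)=\partial U+\cZ U-UZ .
\]
An invertible $U$ with $\mathsf D(U)=0$ conjugates $\partial+Z$ into $\partial+\cZ$.

\begin{lemma}\label{lem:gauge}
\begin{enumerate}
\item There is $U\in1+\vt v^{r+1}\Mat_n(W_R[v])$ with $\mathsf D(U)\in x^{r+1}E_0^{h-1}\Mat_n(\cT_R)$.
\item There is a unique $\hat U\in1+w\Mat_n(W_R[1/p][\![w]\!])$ with $\mathsf D(\hat U)=0$. If $d+\delta\leq p-2$, then $\hat U\in\GL_n(\cT_R)$, and in \emph{(1)} one can take $U\equiv\hat U$ modulo $x^{r+1}E_0^h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $U=1+\vt^{d+1}x^{r+1}C$, with $C\in\Mat_n(\cT_R)$, satisfies the condition on $\mathsf D(U)$. Replace $C$ by its remainder modulo $E_0^h$. This preserves the condition. Now $U$ is a polynomial in $x$ of degree at most $d$, so it lies in $1+\vt v^{r+1}\Mat_n(W_R[v])$. It therefore suffices to find $U$ in $1+\vt^{d+1}x^{r+1}\Mat_n(\cT_R)$.

(1) We have $\mathsf D(1)=\cZ-Z\in\vt^{p-1}x^{r+1}\Mat_n(\cT_R)$. Suppose that $\mathsf D(U)=\vt^{p-1}x^{r+1}E_0^{i-1}C$ with $1\leq i<h$. For any $C'\in\Mat_n(\cT_R)$,
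\[
\mathsf D(x^{r+1}E_0^iC')\equiv ie\,x^e\cdot x^{r+1}E_0^{i-1}C'\pmod{x^{r+1}E_0^i}.
\]
The element $iex^e$ is a unit modulo $E_0$, as $i,e<p$. So by adding a suitable $\vt^{p-1}x^{r+1}E_0^iC'$ to $U$, we make $\mathsf D(U)$ divisible by $\vt^{p-1}x^{r+1}E_0^i$. After $h-1$ steps we are done, since $p-1\geq d+1$.

(2) Write $\cZ=Z+\sum_{l\geq1}Z^{(l)}w^l$ and $\hat U=\sum_{l\geq0}U_lw^l$. As $\partial w=pw$, the equation is
\[
(pl+\ad Z)U_l=-\sum_{i=1}^lZ^{(i)}U_{l-i}.
\]
On the $j$-th component, $pl+\ad Z$ has determinant $\prod p(l+\alpha)$, where $\alpha$ runs over the $n^2$ differences $a_{j-1,i}-a_{j-1,i'}$. This is non-zero since $|\alpha|<1$, so $\hat U$ exists and is unique.

Multiplication by $p^f$ permutes the $a_{j-1,i}$ modulo $\Z$. Two of them lie in one orbit, or in two orbits of total size at most $n$. So each $\alpha$ has a denominator which is prime to $p$ and less than $p^{nf}$. Let $l_0\in[1,l]$ maximize $v_p(l_0+\alpha)$. Then $v_p(l_0+\alpha)\leq nf+\lfloor\log_p(l+1)\rfloor$, and $v_p(l'+\alpha)\leq v_p(l'-l_0)$ for the other $l'\in[1,l]$. Hence
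\[
\sum_{l'=1}^lv_p(l'+\alpha)\leq nf+\lfloor\log_p(l+1)\rfloor+v_p((l-1)!)\leq nf+l-1\leq lnf .
\]
By Cramer's rule and induction, $U_l\in\vt^{-l\delta}\Mat_n(W_R)$. Thus $U_lw^l\in\vt^{l(p-1-\delta)}x^{pl}\Mat_n(W_R)$. If $p-1-\delta\geq d+1$, then $\hat U\in1+\vt^{d+1}x^{r+1}\Mat_n(\cT_R)$, as required.
\end{proof}

\begin{prop}\label{prop:straighten}
There is a flat reduced closed formal subscheme $\tld Y^{\lambda,\tau}\subset\tld Y$ whose integral points are the classes of the horizontal pairs of type $\lambda$. It is stable under $\uG$, and its special fiber corresponds to $\tld M_\F$ under $\tld Y_\F\cong H_\F$. For each affine open $\cU\subset H$, this identification lifts to an isomorphism between $(\tld M\cap\cU)^{\wedge_p}$ and the corresponding open part of $\tld Y^{\lambda,\tau}$.
\end{prop}
\begin{proof}
Let $R$ be the quotient of $\cO(\cU)^{\wedge_p}$ by its $p$-power torsion. Let $(A,Z)$ be the pair over $R$ chosen in Lemma \ref{lem:charts}, so that $\Spf R$ is the flat part of an open formal subscheme of $\tld Y$. Take $U$ as in Lemma \ref{lem:gauge}(1), and put $B=AU\in LG^Q(R)$. The point $([B],Z)\in H(R)$ is congruent to the tautological point modulo $\vt$. It therefore defines an endomorphism $\Psi$ of $\Spf R$ which is the identity modulo $\vt$. As $R$ is flat and complete, $\Psi$ is an automorphism.

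In the basis of the lattice of $[B]$ given by the columns of $B^{-1}$, the operator $E(\partial+Z)$ has matrix
\[
\cP'_B=E(BZ-\partial B)B^{-1}.
\]
Expanding $B=AU$, we find
\begin{equation}\label{eq:key}
\cP_A-\cP'_B=EA\,\mathsf D(U)\,U^{-1}A^{-1}=A\,\frac{E\,\mathsf D(U)}{Q}\,U^{-1}A^\sharp\ \in\ v\Mat_n(\cT_R[1/p]).
\end{equation}
Now specialize at an integral point of $\Spf R$. By \eqref{eq:key}, $\cP_A$ has entries in $\cT_{\cO'}[1/p]$ if and only if $\cP'_B$ does, and then they have the same value at $v=0$. Since $Q\cP'_B$ has entries in $\fS_{\cO'}$, \eqref{eq:quo} shows that $\cP'_B$ then has entries in $\fS_{\cO'}$. By Lemma \ref{lem:connection}, $(A,Z)$ is horizontal if and only if $([B],Z)$ satisfies (M1) and (M2). Moreover $A$ and $B$ have the same elementary divisors along $E=0$.

Thus an integral point is horizontal of type $\lambda$ if and only if its image under $\Psi$ lies in $\tld M^{\nv}$, or equivalently in $\tld M$. The closed formal subscheme $\Psi^{-1}((\tld M\cap\cU)^{\wedge_p})$ is flat and reduced, and has exactly these integral points. By \S\ref{subsec:notation}, these subschemes glue as $\cU$ varies, and the result is stable under $\uG$. The statement on special fibers holds because $\Psi$ is the identity modulo $\varpi$.
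\end{proof}

\section{Comparison with the Emerton--Gee stack}\label{sec:galois}

\subsection{The Galois action in families}
Let $R$ again be flat, $p$-adically complete and topologically of finite type over $\cO$. Let $\bT_R$ be the $p$-adic completion of $\bA_R[x]/(\vt x-v)$. The actions of $\phz$ and $G_K$ extend to it, by $\phz(x)=w$ and $g(x)=[\epsilon]^{\ell(g)}x$.

The sequence $(p,v)$ is regular in $\Ainf$. So a lift of a $k$-basis of $\cO_C^\flat/\pi^\flat$ is a topological basis of $\Ainf$ over $W[\![v]\!]$. It gives compatible isomorphisms of $\fS_R$-modules and of $\cT_R$-modules
\[
\bA_R\cong\Omega[\![v]\!],\qquad\bT_R\cong\Omega\langle x\rangle,
\]
where $\Omega$ is the $p$-adic completion of a free $W_R$-module. We deduce the following facts.
\begin{itemize}
\item The elements $p$, $v$, $E$ are not zero divisors in $\bT_R$, and $\bT_R/x=\bA_R/v$.
\item $\bA_R$ is a closed subring of $\bT_R$, and inherits from it the $(p,v)$-adic topology.
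\item Division by $Q$ extends to $\bT_R[1/p]$, with $\quo(\bA_R)\subset\bA_R$ and $\quo(\bT_R)\subset\vt^{-d}\bT_R$.
\end{itemize}
As $E\in p\bT_R$, the map $\Ainf\to\bT_R$ extends to $A_{\mathrm{cris}}$.

\begin{lemma}\label{lem:regularize}
Let $A\in LG^Q(R)$ and $g\in G_K$. If $C\in\Mat_n(\bT_R)$ satisfies $C\,g(A)=A\,\phz(C)$, then $C\in\Mat_n(\bA_R)$.
\end{lemma}
\begin{proof}
The ideals $(v)$ and $(E)$ of $\Ainf$ are stable under $G_K$, so $Q/g(Q)$ is a unit of $\Ainf$. We have
\[
QC=\frac Q{g(Q)}\,A\,\phz(C)\,g(A^\sharp).
\]
Since $\bT_R=\bA_R+x\bT_R$, we have $\phz(\bT_R)\subset\bA_R+\vt^{p-1}\bT_R$. Suppose that $C$ has entries in $\bA_R+\vt^s\bT_R$, with $s\geq0$. Then $QC$ has entries in $\bA_R+\vt^{s+p-1}\bT_R$. Applying $\quo$, we see that $C$ has entries in $\bA_R+\vt^{s+p-1-d}\bT_R$. As $p-1-d\geq1$ and $\bA_R$ is closed, the lemma follows.
\end{proof}

Put $z=[\epsilon^{1/p}]-1$. The element $\phz(z)/z$ generates the kernel of $\Ainf\to\cO_C$, as does $E$. So $\beta_0=\phz(z)/E$ lies in $z\Ainf^\times$. Also $\phz(z)/z\equiv z^{p-1}$ modulo $p$, so $z^{p-1}\in p\bT_\cO$. Since $\phz(z)=[\epsilon]-1\in p\bT_\cO$ and $p>2$, we have $\log[\epsilon]=\beta E$ with $\beta\in\beta_0(1+p\bT_\cO)$. Finally $v_p(i!)\leq\lfloor\frac{i-1}{p-1}\rfloor$, whence
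\begin{equation}\label{eq:divided}
\beta^{i-1}/i!\in\bT_\cO\qquad(i\geq1).
\end{equation}
The images of $z$ and $v$ in $\cO_C^\flat$ have valuations $\frac1{p-1}<\frac1e$. Therefore
\[
\ovl\bA_R=(\cO_C^\flat/z\fm^\flat)\otimes_{\F_p}R/\varpi
\]
is a quotient of $\bA_R/(\varpi,v)=\bT_R/(\varpi,x)$.

\begin{prop}\label{prop:action}
Let $(A,Z)$ be a horizontal pair over $R$, with underlying module $\fN$. There is a continuous semilinear action of $G_K$ on $\fN\otimes\bA_R$ which commutes with $\phz$, and for which $G_{K_\infty}$ fixes $\fN$. It is compatible with changes of basis and of $R$, and has the following properties.
\begin{enumerate}
\item For $y\in\phz^*\fN$, we have $g(y)=\sum_{i\geq0}\frac{t_g^i}{i!}\nabla'^{\,i}(y)$ in $\phz^*\fN\otimes\bT_R$.
\item The matrix $C_g$ of $g$ has image $1+\ell(g)\beta_0\,c\,\phz^{-1}(Z)$ in $\Mat_n(\ovl\bA_R)$.
\end{enumerate}
\end{prop}
\begin{proof}
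By Lemma \ref{lem:connection}, the operators $E\nabla$ and $\nabla'$ preserve $\cT_R^n$. So does $E^i\nabla^i$, because $E^{i+1}\nabla^{i+1}=(E\nabla-i\,\partial E)E^i\nabla^i$. Let $\cP_i\in\Mat_n(\cT_R)$ be the result of applying $E^i\nabla^i$ to the identity matrix.

We claim that $\cP_i\to0$. From $\nabla\circ A=A\circ\nabla'$ we get $Q\cP_i=AF_i$, where $F_i=QE^i\nabla'^{\,i}(A^\sharp/Q)$. Now $F_0=A^\sharp$ and
\[
F_{i+1}=E\nabla'F_i-\big(rE+(h+i)\,\partial E\big)F_i .
\]
As $E,\partial E\in p\cT_R$, we get $F_i\in p^i\Mat_n(\cT_R)$, and $\cP_i\in p^i\vt^{-d}\Mat_n(\cT_R)$ by \eqref{eq:quo}.

By the claim and \eqref{eq:divided}, the series
\[
C_g=\sum_{i\geq0}\ell(g)^i\,\frac{\beta^i}{i!}\,\cP_i
\]
converges in $\Mat_n(\bT_R)$ and is continuous in $g$. It equals $1$ for $g\in G_{K_\infty}$. We have $t_g=\ell(g)\beta E\in p\bT_R$, and $g(y)=\sum_i\frac{t_g^i}{i!}\partial^iy$ for $y\in\cT_R$, as one checks on powers of $x$. Moreover $\phz(t_g)=pt_g$ and $\nabla'^{\,i}(1)=\gamma^i\phz(\cP_i)$, so $\phz(C_g)=\sum_i\frac{t_g^i}{i!}\nabla'^{\,i}(1)$. The Leibniz rule now gives, for $y\in\cT_R^n$,
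\begin{equation}\label{eq:taylor}
C_g\,g(y)=\sum_{i\geq0}\frac{t_g^i}{i!}\nabla^i(y),\qquad\phz(C_g)\,g(y)=\sum_{i\geq0}\frac{t_g^i}{i!}\nabla'^{\,i}(y).
\end{equation}
Apply the first formula to the columns of $A$. We obtain $C_g\,g(A)=A\,\phz(C_g)$, so $C_g\in\Mat_n(\bA_R)$ by Lemma \ref{lem:regularize}. The second formula and the relation $t_{gg'}=t_g+g(t_{g'})$ give $\phz(C_g)\,g(\phz(C_{g'}))=\phz(C_{gg'})$. As $\phz$ is bijective on $\bA_R$, the $C_g$ define an action. By \eqref{eq:taylor}, it is independent of the basis and satisfies (1).

For (2), the map $\bT_\cO\to\bT_\cO/x\to W(\ovl k)\otimes_{\Z_p}\cO$ kills $\beta$. Its target is torsion free, so it kills $\beta^{i-1}/i!$ for $i\geq2$. Hence $\beta^i/i!$ maps to zero in $\ovl\bA_R$ for $i\geq2$. It remains to note that $\cP_1(0)=\cP(0)=c\,\phz^{-1}(Z)$.
\end{proof}

\subsection{Integral points}
For $R=\cO'$, Proposition \ref{prop:action} attaches to a horizontal pair a representation $\rho(A,Z)=(\fN\otimes W(C^\flat))^{\phz=1}$ of $G_K$ on a free $\cO'$-module of rank $n$.

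\begin{prop}\label{prop:points}
The integral points of $\cX^{\lambda,\tau}$ are exactly the $\rho(A,Z)$ with $(A,Z)$ horizontal of type $\lambda$.
\end{prop}
\begin{proof}
Let $\rho$ be an integral point of $\cX^{\lambda,\tau}$. Choose a basis of $\fN(\rho)$, let $A$ be the matrix of Frobenius, and put $Z=p\phz(X)$, with $X$ as in Proposition \ref{prop:dictionary}. By that proposition, $(A,Z)$ is a pair over $\cO'$ of type $\lambda$. It is horizontal, since $\Pi/E$ is invertible on $|v|\leq|\pi|$. The representations $\rho$ and $\rho(A,Z)$ give two actions of $G_K$ on $\phz^*\fN\otimes W(C^\flat)$, which agree on $G_{K_\infty}$. On $G_L$, both have matrices with entries in $\bA_{\cO'}[1/v]$. These matrices agree over $\bT_{\cO'}[1/pv]$, by Theorem \ref{thm:KL}(3) and Proposition \ref{prop:action}(1), so they are equal. As $G_K=G_LG_{K_\infty}$, we get $\rho\cong\rho(A,Z)$.

Conversely, let $(A,Z)$ be horizontal of type $\lambda$, and put $\rho=\rho(A,Z)$. The matrix $\cN=\cP/E$ satisfies
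\[
\cN=\big(pA\phz(\cN)-\partial A\big)A^{-1},
\]
and $A$ is invertible away from $vE=0$. This formula extends $\cN$ from a disc of radius $\varrho$ to the disc of radius $\varrho^{1/p}$. By induction, $\cN$ extends to the open unit disc, with at most simple poles along the $\phz^i(E)$ for $i\geq0$.

The residue of $\nabla$ on $\fN$ has eigenvalues $a_{j,i}$. So on $\fN\otimes\fS_L$ the operator $m\nabla$, which lies over $u\frac d{du}$, has a residue with non-negative integer eigenvalues. By Lemma \ref{lem:lattices}, the completion of $\fN\otimes\fS_L$ at the prime $(u)$ is contained in a unique stable lattice with nilpotent residue. Let $\fM$ be the intersection of this lattice with $\fN\otimes\fS_L[1/u]$. It is a reflexive module over the two-dimensional regular local ring $\fS_L$, so it is free. The residue on $\phz^*\fM$ is also nilpotent. Hence $\phz^*\fM=\fM$ at $(u)$, while $E^h\fM\subset\phz^*\fM\subset\fM$ at the other primes of height one. So $(\fM,\nabla)$ is a Breuil--Kisin module with connection.

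By Theorem \ref{thm:KL}(1), $(\fM,\nabla)$ comes up to isogeny from a semistable representation of $G_L$. The comparison of actions in the first paragraph shows that this representation is $\rho[1/p]|_{G_L}$. So $\rho$ is semistable over $L$, and by uniqueness its Breuil--Kisin module with connection is $(\fM,\nabla)$. The modules $\fN$ and $\fN(\rho)=\fM^\Delta$ agree after inverting $v$, and their residues have eigenvalues in $\Q\cap[0,1)$. They are therefore equal, by Lemma \ref{lem:lattices}(1). Proposition \ref{prop:dictionary} now shows that $\rho$ has type $(\lambda,\tau)$, and that it is potentially crystalline if $Z$ is semisimple.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Put $Y^{\lambda,\tau}=[\tld Y^{\lambda,\tau}/\uG]$. We will construct an isomorphism $Y^{\lambda,\tau}\cong\cX^{\lambda,\tau}$. The theorem then follows from Proposition \ref{prop:straighten}, with $\tld\cX=\tld Y^{\lambda,\tau}$. For its last assertion, note that both rings represent the framed deformations of $\rhobar$ in $\cX^{\lambda,\tau}$ together with a lift to $\tld\cX$ deforming $x$.

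\emph{Construction of the morphism.} By Lemma \ref{lem:connection}, horizontality of a pair over $R$ amounts to the vanishing of finitely many elements of $R[1/p]$, whose formation commutes with base change. If $R$ is reduced, it can thus be checked at integral points. So Proposition \ref{prop:action} applies over the charts of $\tld Y^{\lambda,\tau}$, over their intersections, and over the charts of $\uG\times\tld Y^{\lambda,\tau}$. Since it is compatible with changes of basis, it defines a morphism $Y^{\lambda,\tau}\to\cX_n$. The preimage of $\cX^{\lambda,\tau}$ in $\tld Y^{\lambda,\tau}$ is closed, and contains all integral points by Proposition \ref{prop:points}. Hence it is everything, and we get
\[
\Theta:Y^{\lambda,\tau}\to\cX^{\lambda,\tau}.
\]

\emph{$\Theta$ is a monomorphism.} Both stacks are $p$-adic and of finite type, so we can check this modulo $\varpi$. Let $R$ be an $\F$-algebra of finite type, and let $(A_1,Z_1)$, $(A_2,Z_2)$ represent two $R$-points of $Y^{\lambda,\tau}$. Restricting to $G_{K_\infty}$, we see that an isomorphism between their images is given by a unique $y\in\GL_n(\fS_R[1/v])$. It satisfies
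\[
A_2\,\phz(y)=yA_1,\qquad C_{2,g}\,g(y)=y\,C_{1,g}\quad(g\in G_K).
\]
The first equation gives $v^d\phz(y)=A_2^\sharp yA_1$. If $y$ had a pole of order $b\geq1$, the left side would have a pole of order $pb-d>b$, which is impossible. The same applies to $y^{-1}$, so $y\in\GL_n(\fS_R)$.

Both $y$ and $g(y)$ map to $y(0)$ in $\Mat_n(\ovl\bA_R)$. By Proposition \ref{prop:action}(2), the second equation gives
\[
\ell(g)\,\beta_0\,c\,\big(\phz^{-1}(Z_2)\,y(0)-y(0)\,\phz^{-1}(Z_1)\big)=0\quad\text{in }\Mat_n(\ovl\bA_R).
\]
We can choose $g$ with $\ell(g)\in\Z_p^\times$, since $\pi^{1/p}\notin K$. Multiplication by $\beta_0$ embeds $k\otimes_{\F_p}R$ in $\ovl\bA_R$. It follows that $Z_2=\phz(y(0))Z_1\phz(y(0))^{-1}$, so $y$ is an isomorphism in $Y^{\lambda,\tau}$.

\emph{$\Theta$ is an isomorphism.} Let $\Spf B\to\cX^{\lambda,\tau}$ be a smooth chart, so that $B$ is flat and reduced. The pullback of $\Theta$ is a monomorphism $\mathcal S\to\Spf B$ of $p$-adic formal schemes of finite type. By Proposition \ref{prop:points}, every integral point of $\Spf B$ factors through $\mathcal S$. In particular each closed point $b$ has a preimage $s$, which is unique. The map $\widehat B_b\to\widehat\cO_{\mathcal S,s}$ is surjective, because $\mathcal S\to\Spf B$ is a monomorphism. Its kernel vanishes at all integral points of $\widehat B_b$, so it is zero. Thus $\mathcal S\to\Spf B$ is a surjective \'etale monomorphism, hence an isomorphism. \qed

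\subsection{Proof of Theorem \ref{thm:period}}
In the proof of Proposition \ref{prop:straighten}, choose $U$ as in Lemma \ref{lem:gauge}(2). At an integral point $(A,Z)$, we have $U=(1+vQC)\hat U$ with $C\in\Mat_n(\cT_{\cO'}[1/p])$, so
\[
AU=(1+vACA^\sharp)A\hat U .
\]
The generic fiber of $[AU]$ is therefore the point defined by the matrix $A\hat U$ along $vE=0$.

Suppose that $(A,Z)$ is horizontal. By uniqueness of $\hat U$, a change of basis $g$ replaces $\hat U$ by $\phz(g)\hat U\phz(g(0))^{-1}$. It thus replaces $A\hat U$ by $gA\hat U\phz(g(0))^{-1}$. So on integral points of $\tld Y^{\lambda,\tau}$, the maps $\Psi$ are independent of the chart and $\uG$-equivariant. By \S\ref{subsec:notation} they glue to an equivariant isomorphism $\tld Y^{\lambda,\tau}\cong\tld M^{\wedge_p}$. Passing to quotients and using $\Theta$ gives the isomorphism of the theorem.

Let $\rho=\rho(A,Z)$ and $D=D_{\mathrm{st}}(\rho[1/p]|_{G_L})$. Put $V_0=\bigoplus_{0\leq i<m}(u^iD)^\Delta$, so that Frobenius identifies $\phz^*V_0$ with the space $V$ of \S\ref{subsec:model}. Taking $\Delta$-invariants, the map $\xi$ of Theorem \ref{thm:KL}(2) gives a horizontal isomorphism from $V_0[\![v]\!]$ to the completion of $\fN[1/p]$ at $v=0$. Use it to identify $V_0$ with $(\fN/v\fN)[1/p]$. The matrix of $\phz^*\xi$ is then a series in $w$ with constant term $1$ which is killed by $\mathsf D$, so it is $\hat U$. As $\xi$ commutes with $\phz$, the matrix of $\xi$ on $V$ is $A\hat U$. By the description of the Hodge filtration in Theorem \ref{thm:KL}(2), the point defined by $(A\hat U,Z)$ is $x(D)$. \qed

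\section{Applications}

\subsection{Equations of bounded size}
We first remove the dependence of the equations on $r$. Put $\mu_{j,i}=\lfloor pa_{j-1,i}\rfloor$. For each $j$, divide $\{1,\dots,n\}$ into blocks by cutting after $i$ whenever $\mu_{j,i}-\mu_{j,i+1}>eh$. Let $P_j\subset\GL_n$ be the corresponding group of block upper triangular matrices, and $\fn_j$ the Lie algebra of its unipotent radical. For $Z_j\in\Lie P_j$, let $\ovl Z_j$ be its block diagonal part. Let $\nu_j$ be the diagonal matrix which equals, on each block, the least $\mu_{j,i}$ of that block. Then
\[
0\leq\mu_{j,i}-\nu_{j,i}\leq r^\circ=(n-1)eh .
\]
Put $Q^\circ=v^{r^\circ}E^h$.

\begin{defn}\label{def:small}
Let $M^{\circ,\nv}\subset\Gr_1^{Q^\circ}\times\fz^\tau$ be the closed subscheme where
\begin{itemize}
\item $Z_j\in\Lie P_j$, and each diagonal block of $Z_j$ has characteristic polynomial $\prod(T-pa_{j-1,i})$, with $i$ running over that block;
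\item conditions (M1)--(M3) hold for the operator $E\cdot(\partial+\ovl Z-\nu)$.
\end{itemize}
Here (M2) still reads $Z=\phz(c^{-1}P)$. Let $M^\circ$ be the reduced flat part of $M^{\circ,\nv}$.
\end{defn}

If all blocks have size one, then $\ovl Z-\nu$ is a constant diagonal matrix, and (M1) is the algebraic monodromy condition of \cite{MLM}.

\begin{prop}\label{prop:small}
There is a Zariski locally trivial fibration $\tld M\to\prod_j\GL_n/P_j$ with fiber $M^\circ$.
\end{prop}
\begin{proof}
At a $\Qpbar$-point of $\tld M$, let $F_j^i$ be the sum of the generalized eigenspaces of $Z_j$ for the eigenvalues which are $\geq i$ as rational numbers. Put $\Lambda_j^0=\sum_{i\geq0}v^{-i}F_j^i[v]$. The residues of $\partial+Z_j$ on $\Lambda_j^0$ and on $\Lambda_j$ both have eigenvalues in $\Q\cap[0,1)$. By Lemma \ref{lem:lattices}(1) the two lattices agree at $v=0$, so
\[
E_j^h\Lambda_j^0\subset E_j^h\Lambda_j\subset\Lambda_j^0 .
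\]
Suppose there is a cut after $l$, and put $i=\mu_{j,l+1}+1$. Then $F_j^i=F_j^{i+eh}$, and this space has dimension $l$. Consider the map which sends an element of $E_j^h\Lambda_j/E_j^hR[v]^n$ to its coefficient of $v^{-i}$. It is a map of vector bundles on $\tld M$. Since $E_j^h$ is monic of degree $eh$, the inclusions above show that its image at our point is $F^i_j$. At an integral point the same inclusions hold with $F_j^i\cap\cO'^n$ in place of $F_j^i$, because all the lattices are saturated. So the map has rank $l$ at all closed points of both fibers of $\tld M$. As $\tld M$ is reduced, its image is a subbundle.

These subbundles define a $\uG$-equivariant morphism $\tld M\to\prod_j\GL_n/P_j$. It is Zariski locally trivial, since $\GL_n\to\GL_n/P_j$ has local sections. Its fiber $M'$ over the standard flags is therefore flat and reduced. The $\Qpbar$-points of $M'$ are those of $\tld M$ which satisfy the first condition of Definition \ref{def:small}. It remains to show that $M'\cong M^\circ$.

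We drop the index $j$. Put $y=E/v^e$, so that $\partial y=e(1-y)$. For $Z\in\Lie P$, let $U$ be the part of degree less than $h$ in $y$ of the series
\[
(1-y)^{Z/e}(1-y)^{-\ovl Z/e}.
\]
It is a polynomial in $y$ and $Z$ with coefficients in $\cO$, because $e,h<p$. We have
\[
U\in1+\sum_{i<h}y^i\fn,\qquad\partial U+ZU-U\ovl Z\in y^{h-1}\fn .
\]
In particular $U\in\GL_n(R[v^{-1}])$. The map
\[
(\Lambda,\kappa,Z)\mapsto(v^\nu U^{-1}\Lambda,\ \kappa\circ Uv^{-\nu},\ Z)
\]
is thus an automorphism of the ind-scheme of triples in which $Z\in\Lie P$ and $\Lambda$ is an arbitrary lattice in $R[v,1/vE]^n$. It suffices to show that it matches the $\Qpbar$-points of $M'$ and $M^\circ$. Note that $v^\nu$ conjugates $\partial+\ovl Z$ into $\partial+\ovl Z-\nu$.

Near a root of $E$, the matrix $v^\nu U^{-1}$ is invertible, so it preserves elementary divisors. The operators $U^{-1}E(\partial+Z)U$ and $E(\partial+\ovl Z)$ differ there by a multiple of $E^h$. So conditions (M1) and (M3) correspond to each other along $E=0$.

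At $v=0$, each $F^i$ lies between two consecutive steps of the standard flag of $P$. It is therefore the same for $Z$ and for $\ovl Z$, and is the sum of its intersections with the blocks. It follows that $v^\nu\Lambda^0$ lies between the standard lattice and $v^{-r^\circ}$ times the standard lattice. By Lemma \ref{lem:lattices}(1), the lattice of any $\Qpbar$-point of $M^\circ$ equals $v^\nu\Lambda^0$ at $v=0$. By the choice of the blocks $\fn F^i\subset F^{i+eh+1}$, so $\fn\Lambda^0\subset v^{eh+1}\Lambda^0$. Hence $U-1$ and $\partial U+ZU-U\ovl Z$ map $\Lambda^0$ into $v\Lambda^0$. So $U$ preserves $\Lambda^0$ at $v=0$ and identifies the residues of $\partial+\ovl Z$ and $\partial+Z$ on it. Thus (M1) and (M2) correspond at $v=0$ as well.
\end{proof}

\subsection{Independence of $p$}\label{subsec:indep}
We now fix $n,e,f,h$, and let $p$, $K$, $\lambda$, $\tau$ and $\cO$ vary.

\begin{lemma}\label{lem:flatten}
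Let $N\to B$ be a morphism of schemes of finite type over $\Z$. There are a morphism $B'\to B$ of finite type and a $B'$-flat closed subscheme $N'\subset N\times_BB'$ with the following property. For every $p$ and $\cO$, each $b\in B(\cO)$ has a lift $b'\in B'(\cO)$ such that $N'_{b'}$ is the reduced flat part of $N_b$.
\end{lemma}
\begin{proof}
We use Noetherian induction on $B$. We may assume that $B$ is integral, with function field of characteristic zero. Over a dense open $B^\circ$, the scheme $N_{\mathrm{red}}$ is flat with geometrically reduced fibers. By \cite[I, Th\'eor\`eme 5.2.2]{RG}, there is a blow-up $B_1\to B$ with center outside $B^\circ$ over which the strict transform of $N_{\mathrm{red}}$ is flat. If the generic point of $b$ lies in $B^\circ$, then $b$ lifts to $B_1$ by properness. The fiber of the strict transform over this lift is flat and has the required generic fiber. The other $b$ factor through the reduced complement of $B^\circ$, to which the induction hypothesis applies.
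\end{proof}

\begin{thm}\label{thm:bounded}
There is a flat morphism $\mathbb M\to\mathbb B$ of schemes of finite type over $\Z$, depending only on $n,e,f,h$, with the following property. For all $p>n(eh+2)$, all $K$ and $\lambda$ and all tame $\tau$, there is $b\in\mathbb B(\cO)$ such that a $\uG$-torsor over $\cX^{\lambda,\tau}$ is Zariski locally isomorphic to $\mathbb M_b^{\wedge_p}$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:twist}, Theorem \ref{thm:main} and Proposition \ref{prop:small}, it suffices to realize the schemes $M^\circ\times\prod_j\GL_n/P_j$ as fibers. There are finitely many possibilities for $\lambda$, for the groups $P_j$, and for the equalities among the $a_{j,i}$. Fix one, and fix the potentially semistable or the potentially crystalline case. Let $B$ be the spectrum of the ring generated over $\Z$ by indeterminates $\mathbf p,\mathbf c_j,\boldsymbol\pi_\iota,\mathbf a_{j,i},\boldsymbol\nu_{j,i}$, subject to $\boldsymbol\pi_\iota^e+\mathbf p\mathbf c_j=0$ for $\iota$ over $j$. Write (M2) as $P_j=c_jZ_{j+1}$, where $P_j$ is the matrix occurring in that condition. Then Definition \ref{def:small} makes sense with these indeterminates in place of $p,c_j,\iota(\pi),a_{j,i},\nu_{j,i}$. As $r^\circ$ depends only on $n,e,h$, it defines a scheme of finite type over $B$. Every $M^{\circ,\nv}$ is its fiber over an $\cO$-point. Apply Lemma \ref{lem:flatten}, multiply by $\prod_j\GL_n/P_j$, and take the disjoint union over the finitely many choices.
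\end{proof}

\begin{cor}\label{cor:HS}
For fixed $n,e,f,h$, only finitely many functions occur as the Hilbert--Samuel function of $R^{\lambda,\tau}_{\rhobar}/\varpi$, with $p$ any prime and $\tau$ tame.
\end{cor}
\begin{proof}
Let $N\to B$ be a morphism of finite type between Noetherian schemes. The local rings of its geometric fibers at closed points have finitely many Hilbert--Samuel functions. Indeed, we may assume $N$ affine and work over an integral closed subscheme $N_1\subset N$. The associated graded algebra of the diagonal section of $N\times_BN_1\to N_1$ is flat over a dense open of $N_1$, where it commutes with base change, and we conclude by Noetherian induction.

For $p>n(eh+2)$, apply this to $\mathbb M\to\mathbb B$ and use the last assertion of Theorem \ref{thm:main}. For the remaining primes there are finitely many $(K,\lambda,\tau)$, and we apply it to a smooth cover of each $\cX^{\lambda,\tau}_\F$.
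\end{proof}

\begin{cor}\label{cor:st}
Fix $n$, $f$ and $\lambda$. There is a scheme $\mathbb M^\lambda$ of finite type over $\Z[\mathbf p]$, with an action of $\GL_n^f$, with the following property. For all large $p$, the stack of semistable representations of $G_{\Q_{p^f}}$ of Hodge type $\lambda$ is the $p$-adic completion of
\[
\big[(\mathbb M^\lambda\otimes_{\Z[\mathbf p],\,\mathbf p\mapsto p}\cO)/\GL_n^f\big].
\]
\end{cor}
\begin{proof}
Take $\tau$ trivial and $c=1$. Definition \ref{def:model}, with $\mathbf p$ in place of $p$, gives a scheme $N$ over $\Z[\mathbf p]$. Let $\mathbb M^\lambda$ be the reduced closure of its fiber over $\Q(\mathbf p)$. It is torsion free over $\Q[\mathbf p]$, hence flat there. So it is flat over $\Z[1/l][\mathbf p]$ for some $l\geq1$. For all but finitely many rational values of $\mathbf p$, its fiber is the reduced fiber of $N$. Thus its specialization at $\mathbf p=p$ is $\tld M^{\lambda,\tau}$ for large $p$, and Theorem \ref{thm:period} applies.
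\end{proof}

\subsection{Components of the Emerton--Gee stack}
Here $\cX^{\eta,\tau}$ and $\tld M^{\eta,\tau}$ denote the potentially semistable versions, and irreducible components have their reduced structure.

\begin{cor}\label{cor:components}
Assume $n\geq2$ and $p>n(e(n-1)+2)$. Every irreducible component of $\cX_{n,\mathrm{red}}$ is isomorphic to $[C/\uG]$, for some tame $\tau$ and some irreducible component $C$ of $\tld M^{\eta,\tau}_\F$.
\end{cor}
\begin{proof}
We first recall the standard argument showing that every $\rhobar:G_K\to\GL_n(\ovl\F_p)$ lies on some $\cX^{\eta,\tau}$ with $\tau$ tame. Since $p\nmid2n$, the representation $\rhobar$ is a local component of a Galois representation attached to mod $p$ automorphic forms on a definite unitary group which is split at the places above $p$ (\cite[Theorems 1.2.2, 1.2.3]{EG}, \cite[\S2]{CEG}). A non-zero smooth mod $p$ representation of a pro-$p$ group has a non-zero invariant vector. So this Hecke eigensystem occurs in trivial weight, with the first principal congruence subgroup as level at $p$. At sufficiently small level away from $p$, it lifts to characteristic zero. The lift has depth zero at $p$. By local-global compatibility \cite{Car}, it gives a potentially semistable lift of $\rhobar$ of Hodge type $\eta$ and tame inertial type.

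There are finitely many tame types. Hence each irreducible component of $\cX_{n,\mathrm{red}}$ is contained in one of the closed substacks $\cX^{\eta,\tau}_\F$, and is then an irreducible component of it. We conclude by Lemma \ref{lem:twist} and Theorem \ref{thm:main}, since $\uG$ is smooth and connected.
\end{proof}

\subsection{Examples}\label{subsec:examples}

\subsubsection{The Fontaine--Laffaille case}
Let $e=1$ and $\tau$ be trivial, and consider the crystalline version. Then $Z=0$ and $\Lambda=\sum_iE^{-i}\mathrm{Fil}^i[v]$ for a filtration of type $\lambda$. So $\tld M$ is a $\uG$-torsor over a flag variety, and $[\tld M/\uG]$ is the smooth stack of Fontaine--Laffaille modules.

This description of $\tld M$ holds for every $h$, but Theorem \ref{thm:main} fails for $K=\Q_p$ and $\lambda=(p-1,0)$. Indeed, let $\chi_1,\chi_2$ be unramified characters with distinct reductions. The representations $\chi_1\oplus\chi_2\varepsilon^{1-p}$ and $\chi_1\varepsilon^{1-p}\oplus\chi_2$ lift the same $\rhobar$. The traces of their crystalline Frobenii differ modulo $\varpi$, so they lie on different components of $\Spec R^{\lambda,\tau}_{\rhobar}$, which is therefore not smooth.

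\subsubsection{Semistable representations of weights $0$ and $2$}
Let $K=\Q_p$ with $p\geq5$, and take $E=v+p$, $\lambda=(2,0)$ and $\tau$ trivial. The points $[g(E+Y)]$, with $g\in\GL_2$ and $Y$ a constant matrix with $Y^2=0$, form an affine open of $\Gr_1^Q$. It contains the points lying over those $\rhobar$ for which $\rhobar\otimes\ovl\varepsilon$ is unramified. The operator in (M1) has matrix
\[
g\,\frac{\big((E+Y)Z-v\big)(E-Y)}{E}\,g^{-1}.
\]
It has no pole exactly when $YZY=-pY$. In characteristic zero (M3) says that $Y\neq0$, so this means $\tr(YZ)=-p$. Evaluating at $v=0$ gives (M2). The model on this chart is thus the reduced flat part of the scheme of triples $(g,Y,Z)\in\GL_2\times\Mat_2\times\Mat_2$ with
\begin{gather*}
\tr Y=\det Y=\tr Z=\det Z=0,\qquad\tr(YZ)=-p,\\
Zg=g\,(Y+YZ-ZY+pZ).
\end{gather*}

\end{document}
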